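\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[round]{natbib}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Multigrid Monte Carlo has no critical slowing down\\
for uniformly convex lattice fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Goodman and Sokal introduced multigrid Monte Carlo in 1986 in order to sample
lattice fields in a number of iterations that does not grow with the correlation
length. Proofs that it achieves this have been confined to Gaussian fields. We
prove it for gradient models with uniformly convex and smooth, but otherwise
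arbitrary, potentials in every dimension $d$. One cycle reduces the relative
entropy by the factor $1-c_d/\kappa^2$, where $\kappa$ is the ellipticity ratio,
whatever the size of the lattice and the correlation length. The proof follows
the analogy between sampling and optimization: a coupling reduces the problem to
the deterministic inequalities that govern nonlinear multigrid minimization. We
also obtain a grid-independent relaxation time when the one-dimensional updates
are Metropolis steps.
\end{abstract}

\section{Introduction}

Fix a dimension $d\ge1$ and a side length $L=2^J$, $J\ge 1$. A field is a real
function $\theta$ on $\Lambda=\{1,\dots,L-1\}^d$, extended by zero to $\ZZ^d$. We
identify it with a vector of $\RR^p$, $p=(L-1)^d$. For $x$ in
$B=\{0,\dots,L-1\}^d$, put $D_i\theta(x)=\theta(x+e_i)-\theta(x)$. We wish to
sample from the density
\begin{equation}\label{model}
\pi(\theta)\propto e^{-f(\theta)},\qquad
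f(\theta)=\sum_{i=1}^d\sum_{x\in B}V_{i,x}\big(D_i\theta(x)\big)+\Psi(\theta),
\end{equation}
where the functions $V_{i,x}$ and $\Psi$ are of class $C^2$. Write
$\ip{\cdot}{\cdot}$ and $\|\cdot\|_2$ for the Euclidean scalar product and norm.
Given a number $\xi\in[1,L]$, which plays the role of the correlation length, set
\[
\|u\|_\xi^2=\sum_{i=1}^d\|D_iu\|_2^2+\xi^{-2}\|u\|_2^2 .
\]
Our assumption is that for some $0<m\le M$, and for some symmetric matrix $S$ of
operator norm at most $M\xi^{-2}$, the inequalities
\begin{equation}\label{ass}
\ip{u}{\nabla^2f(\theta)u}\ge m\|u\|_\xi^2,\qquad |V_{i,x}''|\le M,\qquad
\Big|\frac{\partial^2\Psi(\theta)}{\partial\theta(x)\,\partial\theta(y)}\Big|\le S_{xy}
\end{equation}
hold everywhere. They imply $\ip{u}{\nabla^2f(\theta)u}\le M\|u\|_\xi^2$. We call
$\kappa=M/m$ the ellipticity ratio.

The main example is the massless Ginzburg--Landau, or $\nabla\varphi$, interface
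model \citep{FS97}, in which $\Psi=0$ and $2m\le V_{i,x}''\le M$. It satisfies
\eqref{ass} with $\xi=L$, by the discrete Poincar\'e inequality. Since the
potentials may vary from edge to edge, disorder and nonzero boundary values are
allowed. Massive models are obtained by adding $\Psi=\sum_xU_x(\theta(x))$ with
$m\xi^{-2}\le U_x''\le M\xi^{-2}$. One may also use the massless field as a prior
and add a negative log-likelihood $\Psi=\sum_r\ell_r(\ip{b_r}{\theta})$, where
$0\le\ell_r''\le1$ and the $b_r$ are nonnegative weights with
$\sum_rb_rb_r^\top\preceq ML^{-2}I$.

These measures are badly conditioned. In the massless case, updating one random
site at a time takes at least of order $L^2$ sweeps to decorrelate the lowest
Fourier mode. This is called critical slowing down. The remedy proposed by
\citet{GS86,GS89}, multigrid Monte Carlo (MGMC), is to move the field on all
scales. For $0\le k<J$ and $z\in\Lambda_k=\Lambda\cap2^k\ZZ^d$, define the hat
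function
\[
\psi_{k,z}(x)=2^{k(1-d/2)}\prod_{i=1}^d\big(1-2^{-k}|x_i-z_i|\big)_+ .
\]
An \emph{update} along $\psi=\psi_{k,z}$ is the move
\begin{equation}\label{update}
\theta\longmapsto\theta+t\psi,\qquad
t\in\RR\text{ drawn from the density proportional to }e^{-f(\theta+t\psi)} .
\end{equation}
A \emph{sweep} of level $k$ performs this update once for each $z\in\Lambda_k$,
in any fixed order. The \emph{descent} consists of the sweeps of levels
$0,1,\dots,J-1$. A \emph{cycle} is the descent followed by any fixed sequence of
further sweeps, possibly empty. This covers the V-cycle and the W-cycle of MGMC
with multilinear interpolation, written here on the finest
grid.\footnote{If each level is swept $r$ times during the descent, our results
hold with $c_d/r$ in place of $c_d$. The bound on $\delta_k$ in \eqref{disp}
acquires a factor $r$, and Step 2 of the proof is applied to the last of the $r$
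sweeps.}

When $f$ is quadratic, the mean of this chain follows the linear multigrid
iteration. Goodman and Sokal used this to show that MGMC has no critical slowing
down for Gaussian fields. Whether the same holds for non-Gaussian fields has, to
the best of our knowledge, remained open. We answer this question affirmatively
for the whole class \eqref{ass}.

We draw on the analogy between sampling and optimization studied by
\citet{Dal17}. He coupled the Langevin algorithm with a
stationary process so that the noise cancels, and applied to each realization the
inequality that drives gradient descent. The resulting guarantee turns into the
guarantee for optimization at zero temperature. Our argument is similar in outline,
with a different coupling and with multigrid
minimization in place of gradient descent. Errors will be measured by the
relative entropy $\KL(\nu|\pi)=\int\log(d\nu/d\pi)\,d\nu$, which controls the
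total variation and Wasserstein distances, and by
$\chi^2(\nu|\pi)=\int(d\nu/d\pi-1)^2d\pi$, which governs autocorrelations.

\section{Grid-independent guarantees for the relative entropy}

\begin{theorem}\label{thMain}
There is a constant $c_d\in(0,1)$, depending only on $d$, with the following
property. If $f$ satisfies \eqref{ass} and $P$ is the Markov kernel of a cycle,
then for every probability measure $\nu$,
\begin{enumerate}
\item[\rm(a)] $\KL(\nu P|\pi)\le(1-c_d\kappa^{-2})\,\KL(\nu|\pi)$;
\item[\rm(b)] $\chi^2(\nu P|\pi)\le(1-c_d\kappa^{-2})\,\chi^2(\nu|\pi)$.
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{secProof}. By claim (b), in the stationary chain the
autocorrelation at lag $n$ of any square-integrable observable is at most
$\exp(-c_dn/2\kappa^2)$. Neither $L$ nor $\xi$ appears, so the dynamic critical
exponent is zero, without logarithmic corrections. Earlier work compares with
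this as follows.

\begin{enumerate}
\item[i)] The closest results are those of \citet{GS89} and of \citet{KMS24}, who
develop a complete grid-independent theory that includes linear Bayesian inverse
problems. Both concern Gaussian targets and rely on the linearity of the
iteration. For non-Gaussian targets we know of simulations, heuristic arguments
and invariance properties \citep{EGS91,GP93,LS00}, but of no convergence rate
that is uniform in the lattice.

\item[ii)] \citet{ALZ24} prove that the random-scan Gibbs sampler contracts the
entropy of a strongly log-concave target in a number of sweeps proportional to
the condition number. In the basis of sites this gives $O(\kappa\xi^2)$ sweeps.
Their theorem could be used in a well-conditioned wavelet basis, but that defines
a different chain. MGMC uses linearly dependent directions and visits them in a
fixed order. The general bounds for a fixed order in \citet{GM24} and
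\citet{GDK25} lose powers of the number of coordinates.

\item[iii)] After a Fourier preconditioning, $\pi$ has condition number at most
$\kappa$ and general gradient-based samplers apply. The method of \citet{CCLZ26}
then needs $\kappa p^{1/5}$ gradient evaluations up to logarithms. For
$\kappa\le2$ and constant accuracy, \citet{OAI26} obtains $p^{o(1)}$ evaluations
with unrestricted computation between them. For the targets \eqref{model}, the
next remark shows that logarithmically many cycles are enough.
\end{enumerate}

\begin{remark}
Suppose that the chain starts at a deterministic point $\theta^{(0)}$, and let
$\nu_n$ be its law after $n\ge1$ cycles. Then
\begin{equation}\label{cold}
\KL(\nu_n|\pi)\le(1-c_d\kappa^{-2})^{n-1}
\Big\{f(\theta^{(0)})-\min f+p+\frac p2\log\big((2d+1)\kappa\xi^2\big)\Big\}.
\end{equation}
It suffices to bound the relative entropy after the first sweep of level $0$.
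Each single-site conditional density is at most $((2d+1)M/2\pi)^{1/2}$, so the
density after this sweep is at most the $p$-th power of this number. Each update
raises the expectation of $f$ by at most $1$. Indeed, if $g$ is strongly convex
with minimizer $t^*$ and $t$ has density proportional to $e^{-g}$, then
$\bfE g(t)-g(t^*)\le\bfE[g'(t)(t-t^*)]=1$. Finally,
$\int e^{-f}\le e^{-\min f}(2\pi\xi^2/m)^{p/2}$. These three facts give
\eqref{cold}. In particular, if $f(\theta^{(0)})-\min f$ is polynomial in $L$,
then $O(\kappa^2\log(\kappa L/\varepsilon))$ cycles yield the accuracy
$\varepsilon$.
\end{remark}

\section{Relation with multigrid optimization}\label{secOpt}

Dividing $f$ by a temperature $\tau>0$ leaves $\kappa$, and hence the rate in
Theorem~\ref{thMain}, unchanged. As $\tau\to0$, the update \eqref{update} becomes
an exact minimization along $\psi$, and the cycle becomes a nonlinear multigrid
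method. The same rate holds for this method.

\begin{proposition}\label{propOpt}
Assume \eqref{ass}, and let $\theta'$ be obtained from $\theta$ by a cycle in
which each update minimizes $f$ along its line. Then
$f(\theta')-\min f\le(1-c_d\kappa^{-2})(f(\theta)-\min f)$.
\end{proposition}

The proof of this proposition follows the theory of subspace correction
\citep{Xu92,TX02} and rests on four facts.
\begin{enumerate}
\item If a sweep lowers $f$ only a little, then it moves the field only a little.
\item After such a sweep, the derivatives of $f$ along the hats of that level are
small.
\item Taken together, the later sweeps do not spoil these derivatives.
\item If the derivatives are small on all levels, then $f$ is close to its
minimum.
\end{enumerate}

For the sampler the first fact is false: even in equilibrium, every sweep moves
the field by a large amount. We restore it by a coupling. On each line, we
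generate the current point and its equilibrium replacement from the same uniform
variable. The resulting process has the marginals of MGMC, but it moves only when
entropy is lost. The second fact then holds for the Fisher information. In the
fourth, the segment that joins the current point to the minimizer is replaced by
a triangular transport map onto $\pi$.

The third fact is deterministic and is used without change for sampling. For a
quadratic $f$ it is usually derived from a strengthened Cauchy--Schwarz
inequality, which relies on some regularity of the coefficients. Here the
coefficients $V_{i,x}''(D_i\theta(x))$ have no regularity, and they change during
the descent. We use instead a Carleson-type estimate for a nonlinear paraproduct
(Lemma~\ref{lemPara}). It is this estimate that removes all dependence on the
number of levels.

\section{Guarantees for the Metropolis version}

For non-quadratic potentials, the draw \eqref{update} is commonly replaced by a
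Metropolis step. More generally, let $\rho\in[0,1)$. Call a Markov kernel a
\emph{$\rho$-update} along $\psi$ if it moves the field only along $\psi$ and if,
on each line, it preserves the conditional law of $\pi$ and has $L^2$ operator
norm at most $\rho$ on the functions of conditional mean zero.

\begin{theorem}\label{thMet}
Assume \eqref{ass}, and let $\widetilde P$ be the kernel of a cycle made of
$\rho$-updates. Then, for every $\nu$,
\[
\chi^2(\nu\widetilde P|\pi)\le
\Big(1-\frac{c_d(1-\rho^2)}{8\kappa^2}\Big)\chi^2(\nu|\pi).
\]
\end{theorem}

Consider a density proportional to $e^{-g}$ on $\RR$, with $0<a\le g''\le b$. The
random-walk Metropolis kernel with $\mathcal N(0,1/b)$ increments is a positive
operator \citep[Lemma~3.1]{Bax05}, and its spectral gap is at least $ca/b$ for a
universal $c>0$ \citep[Theorem~1]{ALPW24}. One Metropolis step along $\psi$ with
proposal variance $1/(M\|\psi\|_\xi^2)$ is therefore a $\rho$-update with
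$\rho=1-c/\kappa$, and the relaxation time is $O(\kappa^3)$ cycles.

If $\Psi$ is a sum of single-site terms, such a step at level $k$ involves
$O(2^{kd})$ terms of $f$, so a V-cycle costs $O(p\log L)$ operations. In
equilibrium, an effectively independent sample of a field with $p$ sites thus
costs $O(\kappa^3p\log L)$ operations.

\section{Discussion and outlook}

Under uniform convexity, MGMC converges at a grid-independent rate, as does
multigrid minimization, and the same deterministic inequalities account for both
results. We have not optimized $c_d$, and we do not know whether the power
$\kappa^2$ is necessary.

Some restriction on the potential is to be expected, since the simulations of
\citet{GS86,GS89} indicate that MGMC does not remove critical slowing down for
the double-well $\varphi^4$ model. Our theorems leave open the intermediate cases
of convex potentials whose second derivative vanishes or is unbounded, and of
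mildly non-convex gradient models. They also do not cover piecewise constant
interpolation, for which Lemma~\ref{lemOne} fails.

\section{Proofs}\label{secProof}

We begin with the deterministic material shared by Theorem~\ref{thMain} and
Proposition~\ref{propOpt}. The notation $a\lesssim b$ means $a\le Cb$ with $C$
depending only on $d$. We take for $c_d$ the smaller of the constants produced by
the two proofs.

Let $K$ be the largest $k\le J-1$ such that $2^k\le\xi$. Then
$2^K\le\xi\le2^{K+1}$. An update never increases the relative entropy, and a line
minimization never increases $f$. It is thus enough to study the sweeps of levels
$0,\dots,K$ with which the cycle begins.

Let $E_k$ be the span of the hats of level $k$, so that
$\RR^p=E_0\supset E_1\supset\cdots$. For $k<K$, let $W_k$ be the Euclidean
orthogonal complement of $E_{k+1}$ in $E_k$, and let $W_K=E_K$. Put
$\|u\|_{(k)}=2^{-k}\|u\|_2$. For a function $g$ on $B$ and $0\le j\le J$, let
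$A_jg$ be obtained by averaging $g$ over each dyadic cube of side $2^j$. The
following three lemmas are proved in Section~\ref{secLem}.

\begin{lemma}\label{lemOne}
Let $k\le K$ and $u=\sum_{z\in\Lambda_k}t_z\psi_{k,z}$.
\begin{enumerate}
\item[\rm(a)] We have $3^{-d}\|t\|_2^2\le\|u\|_{(k)}^2\le\|t\|_2^2$ and
$\|\psi_{k,z}\|_\xi\gtrsim1$.
\item[\rm(b)] The matrix
$H^k_{zz'}=\sup_\theta|\ip{\psi_{k,z}}{\nabla^2f(\theta)\psi_{k,z'}}|$ has
operator norm $\lesssim M$.
\item[\rm(c)] The function $g=D_iu$ satisfies $\|g\|_2\lesssim\|u\|_{(k)}$,
$A_Jg=0$ and, for $0\le j\le J$,
\[
\|A_jg-\mathbf 1_{\{j\le k\}}\,g\|_2\lesssim2^{-|j-k|/2}\|u\|_{(k)} .
\]
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lemSplit}
If $v=\sum_{k=0}^Kw_k$ with $w_k\in W_k$, then
$\sum_k\|w_k\|_{(k)}^2\lesssim\|v\|_\xi^2$.
\end{lemma}

\begin{lemma}\label{lemCross}
For every field $\theta$ and all $\delta_k,w_k\in E_k$, $0\le k\le K$,
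\[
\Big|\sum_{k=0}^K\Big\langle\nabla f\Big(\theta+\sum_{l>k}\delta_l\Big)
-\nabla f(\theta),\,w_k\Big\rangle\Big|
\lesssim M\Big(\sum_k\|\delta_k\|_{(k)}^2\Big)^{1/2}
\Big(\sum_k\|w_k\|_{(k)}^2\Big)^{1/2}.
\]
\end{lemma}

We shall also use the one-dimensional transport inequality \citep{Tal96,OV00}.
Let $\gamma$ have density $e^{-g}$ on $\RR$ with $g''\ge a>0$, and let $R$ be the
increasing rearrangement of an absolutely continuous law $\mu$ onto $\gamma$.
Then
\begin{equation}\label{tal}
\int(R(t)-t)^2\,\mu(dt)\le\frac2a\,\KL(\mu|\gamma).
\end{equation}

\subsection{Proof of Theorem~\ref{thMain}}

Call a function $h$ on $\RR^p$ \emph{regular} if it is of class $C^1$, lies
between two positive constants and has a bounded gradient. Until Step 5 we assume
that $\nu=h\pi$ with $h$ regular.

An update along $\psi$ transforms $h\pi$ into $(P_\psi h)\pi$, where
\[
P_\psi h(\theta)=\frac{\int h(\theta+t\psi)e^{-f(\theta+t\psi)}dt}
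{\int e^{-f(\theta+t\psi)}dt}=\pi^\lambda(h).
\]
Here $\lambda$ is the line $\theta+\RR\psi$ and $\pi^\lambda$ is the conditional
law of $\pi$ on it. Differentiating in a direction $u$ gives
\begin{equation}\label{comm}
\partial_uP_\psi h=\pi^\lambda(\partial_uh)-\mathrm{Cov}_{\pi^\lambda}(h,\partial_uf).
\end{equation}
The function $\partial_uf$ is Lipschitz, and the variance of $\pi^\lambda$ is
bounded uniformly in $\lambda$. Hence $P_\psi h$ is again regular.

Let $\mu_k=h_k\pi$ be the law after the sweep of level $k$, and let
$\mu_{-1}=\nu$. Define
\[
\Gamma_k=\KL(\mu_{k-1}|\pi)-\KL(\mu_k|\pi),\qquad
\Gamma=\sum_{k=0}^K\Gamma_k=\KL(\nu|\pi)-\KL(\mu_K|\pi).
\]

\paragraph{Step 1: the coupling.}
Consider one update, along $\psi=\psi_{k,z}$, which transforms a law $\mu$ into a
law $\mu'$. The two laws induce the same distribution on the lines $\lambda$, and
their conditional laws on $\lambda$ are $\mu^\lambda$ and $\pi^\lambda$. Given
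$Z\sim\mu$, apply to it the increasing rearrangement of $\mu^\lambda$ onto
$\pi^\lambda$ on its own line. This produces a point $Z+t_{k,z}\psi$ of law
$\mu'$. By \eqref{tal} with $a=m\|\psi\|_\xi^2$, Lemma~\ref{lemOne}(a) and the
chain rule for the relative entropy,
\[
\bfE[t_{k,z}^2]\lesssim\frac1m\,\bfE\big[\KL(\mu^\lambda|\pi^\lambda)\big]
=\frac1m\big\{\KL(\mu|\pi)-\KL(\mu'|\pi)\big\}.
\]
Start from $Z_{-1}\sim\nu$ and apply these rearrangements one after another. Let
$Z_k\sim\mu_k$ be the point reached at the end of level $k$. Put $X=Z_K$ and
$\delta_k=Z_{k-1}-Z_k\in E_k$. Then
\begin{equation}\label{disp}
Z_k=X+\sum_{l>k}\delta_l,\qquad
\bfE\|\delta_k\|_{(k)}^2\le\sum_z\bfE[t_{k,z}^2]\lesssim\frac{\Gamma_k}m .
\end{equation}

\paragraph{Step 2: the Fisher information after a sweep.}
The computation is akin to the sweeping-out relations of \citet{SZ92}. Let the
update along $\psi_{k,z'}$ transform $\mu=h\pi$ into $\mu'=h'\pi$, and let
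$u=\psi_{k,z}$. Since $\mu^\lambda=(h/h')\pi^\lambda$, dividing \eqref{comm} by
$h'$ gives
\[
\partial_u\log h'=\mu^\lambda(\partial_u\log h)
-\big\{\mu^\lambda(\partial_uf)-\pi^\lambda(\partial_uf)\big\}.
\]
The function $t\mapsto\partial_uf(\theta+t\psi_{k,z'})$ is $H^k_{zz'}$-Lipschitz.
By the coupling of Step 1, the term in braces is therefore at most
$H^k_{zz'}\,\bfE[\,|t_{k,z'}|\mid\lambda\,]$ in absolute value. The inequalities
of Jensen and Minkowski yield
\[
\|\partial_u\log h'\|_{L^2(\mu')}\le\|\partial_u\log h\|_{L^2(\mu)}
+H^k_{zz'}\,(\bfE[t_{k,z'}^2])^{1/2}.
\]
Just after the update along $u$ itself, the derivative along $u$ of the density
with respect to $\pi$ is zero. Summing over the remaining updates of the sweep,
we obtain
\[
\|\partial_{\psi_{k,z}}\log h_k\|_{L^2(\mu_k)}
\le\sum_{z'}H^k_{zz'}\,(\bfE[t_{k,z'}^2])^{1/2}.
\]
By Lemma~\ref{lemOne}(b) and \eqref{disp}, the sum over $z$ of the squares of
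these quantities is $\lesssim M^2\Gamma_k/m$. Let $w$ be any square-integrable
random element of $E_k$. Expanding it in the hats and using
Lemma~\ref{lemOne}(a), we get
\begin{equation}\label{fisher}
\big|\bfE\ip{\nabla\log h_k(Z_k)}{w}\big|
\lesssim M(\Gamma_k/m)^{1/2}\big(\bfE\|w\|_{(k)}^2\big)^{1/2}.
\end{equation}

\paragraph{Step 3: a triangular map adapted to the levels.}
Triangular maps were used by \citet{ALZ24} to split the entropy among
coordinates. Here we use one to split it among levels. Take an orthonormal basis
of $\RR^p$ that lists bases of $W_0,\dots,W_K$ in this order. In this step, the
index $a\in\{1,\dots,p\}$ refers to the coordinates in this basis.

Let $q_k=h_k\pi$ be the Lebesgue density of $Z_k$, let $q^{a}$ be the density of
$X_{\le a}=(X_1,\dots,X_a)$, and put $s_a=\partial_a\log q^{a}$. Both $q_k$ and
$\nabla q_k$ are dominated by a multiple of a Gaussian density. The marginals of
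$q_k$ are thus positive and $C^1$, and they can be differentiated under the
integral sign.

Suppose that the $a$-th basis vector belongs to $W_k$. By \eqref{disp}, $Z_k-X$
lies in $\bigoplus_{l>k}W_l$. Hence $Z_k$ and $X$ have the same first $a$
coordinates, so $q^{a}$ is also a marginal of $q_k$. It follows that
\begin{equation}\label{score}
s_a(X_{\le a})=\bfE\big[\partial_a\log h_k(Z_k)-\partial_af(Z_k)\,\big|\,X_{\le a}\big].
\end{equation}
In particular, $s_a(X_{\le a})$ is square-integrable.

Let $T$ be the Knothe--Rosenblatt map from $\mu_K$ to $\pi$. Its component $T_a$
depends only on $y_{\le a}$. As a function of $y_a$, it is the increasing
rearrangement of the conditional law of $X_a$ given $X_{<a}=y_{<a}$ onto the
conditional law under $\pi$ of the $a$-th coordinate given that the earlier ones
equal $T_{<a}(y_{<a})$. This function of $y_a$ is $C^1$, and its derivative is
the ratio of the two conditional densities. Multiplying over $a$ gives
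\begin{equation}\label{jac}
q_K(y)=\pi(T(y))\prod_{a=1}^p\partial_aT_a(y).
\end{equation}
Put $v=T(X)-X$, which is square-integrable, and let $w_k$ be its component in
$W_k$. We claim that
\begin{equation}\label{ibp}
\bfE[\partial_aT_a(X)-1]=-\bfE[s_a(X_{\le a})\,v_a].
\end{equation}
For almost every $y_{<a}$, the functions $(T_a-y_a)q^{a}$ and
$(T_a-y_a)\partial_aq^{a}$ are integrable in $y_a$. We can therefore integrate by
parts on intervals increasing to $\RR$, chosen so that the first function tends
to zero at their endpoints. Since $\partial_aT_a\ge0$, monotone convergence
allows us to pass to the limit. Integration in $y_{<a}$ then proves \eqref{ibp}.

We now use \eqref{jac}, then strong convexity, the inequality $\log r\le r-1$ and
\eqref{ibp}:
\begin{align*}
\KL(\mu_K|\pi)&=\bfE\Big[f(X)-f(X+v)+\sum_a\log\partial_aT_a(X)\Big]\\
&\le-\bfE\ip{\nabla f(X)}{v}-\frac m2\bfE\|v\|_\xi^2-\sum_a\bfE[s_a(X_{\le a})v_a].
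\end{align*}
As $v_a$ is a function of $X_{\le a}$, we may substitute \eqref{score} and drop
the conditioning. This gives
\begin{equation}\label{key}
\KL(\mu_K|\pi)+\frac m2\bfE\|v\|_\xi^2\le
\bfE\sum_{k=0}^K\ip{\nabla f(Z_k)-\nabla f(X)}{w_k}
-\sum_{k=0}^K\bfE\ip{\nabla\log h_k(Z_k)}{w_k}.
\end{equation}

\paragraph{Step 4: the deterministic inequalities.}
By \eqref{disp}, Lemma~\ref{lemCross} applies to every realization of the first
sum in \eqref{key}. The second sum is bounded by \eqref{fisher}. The
Cauchy--Schwarz inequality and Lemma~\ref{lemSplit} then show that, for some $C$
depending only on $d$,
\[
\KL(\mu_K|\pi)\le CM(\Gamma/m)^{1/2}\big(\bfE\|v\|_\xi^2\big)^{1/2}
-\frac m2\bfE\|v\|_\xi^2\le\frac{C^2\kappa^2}2\,\Gamma .
\]
Since $\Gamma=\KL(\nu|\pi)-\KL(\mu_K|\pi)$ and $\kappa\ge1$, claim (a) follows
for regular densities, with $c_d=2/(2+C^2)$.

\paragraph{Step 5: general initial laws.}
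Let $\KL(\nu|\pi)<\infty$. By truncating $d\nu/d\pi$ from above and below,
mollifying and normalizing, we obtain laws $\nu^{(n)}$ with regular densities
such that $\nu^{(n)}\to\nu$ in total variation and
$\KL(\nu^{(n)}|\pi)\to\KL(\nu|\pi)$. Then $\nu^{(n)}P\to\nu P$ in total
variation, and (a) follows from the lower semicontinuity of the relative entropy.

For (b), let $g$ be bounded with $\pi(g)=0$. We have
$\KL((1+\varepsilon g)\pi|\pi)=\varepsilon^2\pi(g^2)/2+O(\varepsilon^3)$, and a
cycle transforms $(1+\varepsilon g)\pi$ into $(1+\varepsilon P^*g)\pi$, where
$P^*$ is the adjoint in $L^2(\pi)$. Letting $\varepsilon\to0$ in (a) gives
$\pi((P^*g)^2)\le(1-c_d\kappa^{-2})\pi(g^2)$. This extends by density to all
centered $g\in L^2(\pi)$, which is (b).\qed

\subsection{Proof of Proposition~\ref{propOpt}}

Let $Z_k$ now be the deterministic iterate after level $k$, with $Z_{-1}=\theta$.
Let $t_{k,z}$ be the steps, and put $\Gamma_k=f(Z_{k-1})-f(Z_k)$. Define $X$ and
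$\delta_k$ as before. A line minimization lowers $f$ by at least
$\frac m2\|\psi_{k,z}\|_\xi^2t_{k,z}^2$, so \eqref{disp} holds. It also sets the
derivative of $f$ along $\psi_{k,z}$ to zero, so
$|\ip{\nabla f(Z_k)}{\psi_{k,z}}|\le\sum_{z'}H^k_{zz'}|t_{k,z'}|$. Hence
\eqref{fisher} holds with $\nabla f$ in place of $\nabla\log h_k$. Let $X+v$ be
the minimizer of $f$, and let $w_k$ be the component of $v$ in $W_k$. Strong
convexity gives
\[
f(X)-\min f+\frac m2\|v\|_\xi^2\le
\sum_k\ip{\nabla f(Z_k)-\nabla f(X)}{w_k}-\sum_k\ip{\nabla f(Z_k)}{w_k}.
\]
This is the counterpart of \eqref{key}, and we conclude as in Step 4.\qed

\subsection{Proof of Theorem~\ref{thMet}}

In this proof, norms and scalar products are those of $L^2(\pi)$. It suffices to
treat the descent, because later updates do not increase $\chi^2$. Let
$R_1,\dots,R_n$ be its $\rho$-updates. Let $P_1,\dots,P_n$ be the corresponding
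exact updates, which are orthogonal projections. Take a centered $g_0$ with
$\|g_0\|=1$, and put $g_j=R_j^*g_{j-1}$ and $\Gamma=1-\|g_n\|^2$. We need a lower
bound on $\Gamma$, so we may assume $g_n\ne0$.

Write $g_j=P_jg_{j-1}+e_j$, where $e_j=R_j^*(I-P_j)g_{j-1}$. Then $P_je_j=0$ and
$\|e_j\|\le\rho\|(I-P_j)g_{j-1}\|$. Therefore
\[
\|g_{j-1}\|^2-\|g_j\|^2=\|(I-P_j)g_{j-1}\|^2-\|e_j\|^2\ge(1-\rho^2)\|e_j\|^2,
\]
and so $\sum_j\|e_j\|^2\le\Gamma/(1-\rho^2)$.

Let $u_n=g_n/\|g_n\|$ and $u_{j-1}=P_ju_j$. An operator and its adjoint have the
same norm, so Theorem~\ref{thMain}(b) for the exact descent gives
\[
\eta:=\sum_j\|u_j-u_{j-1}\|^2=1-\|u_0\|^2\ge c_d\kappa^{-2}.
\]
We have $\ip{g_j}{u_j}=\ip{g_{j-1}}{u_{j-1}}+\ip{e_j}{u_j-u_{j-1}}$. Summing over
$j$, we find
\[
1-\Gamma\le\|g_n\|\le(1-\eta)^{1/2}+\Big(\frac{\eta\Gamma}{1-\rho^2}\Big)^{1/2}
\le1-\frac\eta2+\frac\eta4+\frac\Gamma{1-\rho^2}.
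\]
Thus $\Gamma\ge(1-\rho^2)\eta/8$.\qed

\subsection{Proofs of lemmas}\label{secLem}

We use repeatedly that the matrix $(2^{-|j-k|/2})_{j,k}$ defines a bounded
operator on $\ell^2$, by Young's convolution inequality.

\begin{proof}[Proof of Lemma~\ref{lemOne}]
Put $\ell=2^k$.

(a) In one dimension, the Gram matrix of the functions $(1-|x-z|/\ell)_+$ is
tridiagonal. Its diagonal entries are $(2\ell^2+1)/3\ell$ and the adjacent
entries are $(\ell^2-1)/6\ell$, so its spectrum lies in $[\ell/3,\ell]$. Taking
tensor products gives the first claim. The same values give
$\|D_i\psi_{k,z}\|_2^2\ge2(2/3)^{d-1}$.

(b) The function $D_i\psi_{k,z}$ is bounded by $\ell^{-d/2}$ and supported in
$C_z=z+\{-\ell,\dots,\ell-1\}^d\subset B$. Each point belongs to at most $2^d$ of
the sets $C_z$. Hence
\begin{equation}\label{overlap}
\Big\|\ell^{-d/2}\sum_z|t_z|\mathbf 1_{C_z}\Big\|_2\le2^d\|t\|_2 .
\end{equation}
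By \eqref{ass},
$0\le H^k_{zz'}\le Md\,\ell^{-d}\ip{\mathbf 1_{C_z}}{\mathbf 1_{C_{z'}}}
+\ip{\psi_{k,z}}{S\psi_{k,z'}}$. By \eqref{overlap} and (a), the norm of $H^k$ is
at most $Md4^d+M\xi^{-2}\ell^2$, and $\ell\le\xi$.

(c) The bound on $\|g\|_2$ follows from \eqref{overlap} and (a). Each
$D_i\psi_{k,z}$ has sum zero, so $A_Jg=0$.

Let $j\le k$. On each dyadic cube of side $\ell$, the function $D_i\psi_{k,z}$
equals $\pm\ell^{-d/2}$ times a product of affine functions with values in
$[0,1]$ and slopes $\pm1/\ell$, or it vanishes. Therefore
$|(A_j-I)D_i\psi_{k,z}|\le d\,2^{j-k}\ell^{-d/2}\mathbf 1_{C_z}$, and
\eqref{overlap} gives the claim.

Let $j>k$, and let $Q$ be a dyadic cube of side $2^j$. The sum of $D_i\psi_{k,z}$
over $Q$ vanishes unless $C_z$ meets both $Q$ and its complement. Let $N(Q)$ be
the set of these nodes $z$. They lie on the faces of the cube, so
$|N(Q)|\lesssim2^{(j-k)(d-1)}$. For each of them the sum is at most
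$2^d\ell^{d/2}$ in absolute value. By the Cauchy--Schwarz inequality,
\[
\sum_{x\in Q}(A_jg)(x)^2=2^{-jd}\Big(\sum_{x\in Q}g(x)\Big)^2
\lesssim2^{k-j}\sum_{z\in N(Q)}t_z^2 .
\]
Each node belongs to at most $2^d$ of the sets $N(Q)$. We conclude by summing
over $Q$ and using (a).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemSplit}]
This is a lattice form of a classical multilevel estimate \citep{Xu92}. For the
last level, $\|w_K\|_{(K)}\le2^{-K}\|v\|_2\le2\|v\|_\xi$.

Let $k<K$. The operators $\mathcal L_i=D_i^\top D_i$ on $\RR^p$ are positive and
commute. The spectrum of $\mathcal L=\sum_i\mathcal L_i$ lies in $(0,4d]$. In one
dimension, subtract from $u$ its piecewise linear interpolant on the grid of mesh
$\ell=2^{k+1}$. The difference vanishes at the ends of each cell, and it has the
same second differences as $u$ inside the cell. The least Dirichlet eigenvalue of
a cell is $4\sin^2(\pi/2\ell)\ge4^{-k}$, so the norm of the difference is at most
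$4^k\|\mathcal L_1u\|_2$.

In dimension $d$, the orthogonal projection $\Pi$ onto $E_{k+1}$ is a product of
$d$ commuting one-dimensional projections $\Pi_i$. Hence
\[
\|u-\Pi u\|_2^2\le\sum_i\|u-\Pi_iu\|_2^2\le16^k\sum_i\|\mathcal L_iu\|_2^2
\le16^k\|\mathcal Lu\|_2^2 .
\]
The component of $u$ in $W_k$ thus has norm at most
$\min(\|u\|_2,4^k\|\mathcal Lu\|_2)$.

Write $v=\sum_{j\ge0}v^j$, where $v^j$ is the spectral component of $v$ for the
eigenvalues of $\mathcal L$ in $(d4^{-j},d4^{1-j}]$. Put
$\gamma_j^2=\ip{v^j}{\mathcal Lv^j}$. Then $\|v^j\|_2\le2^j\gamma_j$,
$\|\mathcal Lv^j\|_2\lesssim2^{-j}\gamma_j$ and
$\sum_j\gamma_j^2\le\|v\|_\xi^2$. It follows that
$\|w_k\|_{(k)}\lesssim\sum_j2^{-|j-k|}\gamma_j$, and Young's inequality completes
the proof.
\end{proof}

Lemma~\ref{lemCross} needs one more ingredient. The operators
$\Delta_j=A_j-A_{j+1}$, $0\le j<J$, are mutually orthogonal projections whose sum
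is $I-A_J$. When $a_s$ does not depend on $s$, the next lemma is the classical
$L^2$ bound for dyadic paraproducts. Its proof adapts the Carleson embedding
argument.

\begin{lemma}\label{lemPara}
Let $a_s(x)$, for $s\in\RR$ and $x\in B$, be continuous in $s$ and bounded by $M$
in absolute value. For a function $G$ on $B$, put
$\Phi[G](x)=\int_0^{G(x)}a_s(x)\,ds$. Then
\[
\sum_{j=0}^{J-1}\big\|\Delta_j\Phi[A_{j+1}G]\big\|_2^2\le8M^2\|G\|_2^2 .
\]
\end{lemma}

\begin{proof}
The operator $\Delta_j$ acts separately within each dyadic cube of side
$2^{j+1}$, and $A_{j+1}G$ is constant on such a cube. Hence
\[
\big(\Delta_j\Phi[A_{j+1}G]\big)(x)=\int_0^{A_{j+1}G(x)}(\Delta_ja_s)(x)\,ds .
\]
For $j<J$, let $G_j^*=\max_{j<l\le J}|A_lG|$ and
$Y_{j,s}=G_j^*\,\mathbf 1_{\{G_j^*\ge|s|\}}$. Let $Y_{J,s}=0$. By the
Cauchy--Schwarz inequality, the square of the last display is at most
$\int_\RR Y_{j,s}(x)\,(\Delta_ja_s)(x)^2\,ds$.

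Fix $s$. The function $Y_{l,s}-Y_{l+1,s}$ is nonnegative, and it is constant on
each dyadic cube $Q$ of side $2^{l+1}$. On such a cube, orthogonality gives
$\sum_{x\in Q}\sum_{j\le l}(\Delta_ja_s)(x)^2\le\sum_{x\in Q}a_s(x)^2\le M^2|Q|$.
Summation by parts therefore yields
\[
\sum_{x}\sum_jY_{j,s}(\Delta_ja_s)^2
=\sum_l\sum_x(Y_{l,s}-Y_{l+1,s})\sum_{j\le l}(\Delta_ja_s)^2
\le M^2\sum_xY_{0,s}.
\]
The integral of the right-hand side over $s$ equals $2M^2\|G_0^*\|_2^2$. Doob's
maximal inequality gives $\|G_0^*\|_2\le2\|G\|_2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemCross}]
Put $\alpha_k=\|\delta_k\|_{(k)}$ and $\beta_k=\|w_k\|_{(k)}$. The gradient of
$\Psi$ is $M\xi^{-2}$-Lipschitz and $2^K\le\xi$. The contribution of $\Psi$ is
therefore at most
\[
M\xi^{-2}\Big(\sum_{l\le K}2^l\alpha_l\Big)\Big(\sum_{k\le K}2^k\beta_k\Big)
\le4M\|\alpha\|_2\|\beta\|_2 .
\]

Now fix a direction $i$. Define $\Phi$ as in Lemma~\ref{lemPara}, with
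$a_s(x)=V_{i,x}''(D_i\theta(x)+s)$. The map $\Phi$ is $M$-Lipschitz for
$\|\cdot\|_2$. Put
\[
G=\sum_lD_i\delta_l,\qquad G_j=\sum_{l>j}D_i\delta_l,\qquad b_k=D_iw_k .
\]
The edges of direction $i$ contribute $\sum_k\ip{\Phi[G_k]}{b_k}$. Since
$A_Jb_k=0$, we have $b_k=\sum_j\Delta_jb_k$. The contribution thus equals
$\Sigma_1+\Sigma_2+\Sigma_3$, where
\begin{align*}
\Sigma_1&=\sum_{j,k}\ip{\Phi[G_k]-\Phi[G_j]}{\Delta_jb_k},\\
\Sigma_2&=\sum_{j,k}\ip{\Phi[G_j]-\Phi[A_{j+1}G]}{\Delta_jb_k},\\
\Sigma_3&=\sum_{j,k}\ip{\Delta_j\Phi[A_{j+1}G]}{\Delta_jb_k}.
\end{align*}
Let $r_j=\sum_l2^{-|j-l|/2}\alpha_l$, so that $\|r\|_2\lesssim\|\alpha\|_2$.
Lemma~\ref{lemOne}(c) provides the bounds
\begin{gather*}
\|\Delta_jb_k\|_2\lesssim2^{-|j-k|/2}\beta_k,\qquad
\|G_k-G_j\|_2\lesssim\sum_{l:\,|l-k|\le|j-k|}\alpha_l,\\
\|G_j-A_{j+1}G\|_2\lesssim r_j,\qquad\|\Delta_jG\|_2\lesssim r_j .
\end{gather*}
In $\Sigma_1$ we sum first over the indices $j$ with $|j-k|\ge|l-k|$. We obtain
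\[
|\Sigma_1|\lesssim M\sum_{k,l}2^{-|l-k|/2}\alpha_l\beta_k,\qquad
|\Sigma_2|\lesssim M\sum_{j,k}2^{-|j-k|/2}r_j\beta_k ,
\]
and both are $\lesssim M\|\alpha\|_2\|\beta\|_2$. Finally, $A_JG=0$, so
$\|G\|_2^2=\sum_j\|\Delta_jG\|_2^2\lesssim\|\alpha\|_2^2$. Young's inequality and
Lemma~\ref{lemPara} give
\[
|\Sigma_3|\lesssim\Big(\sum_j\|\Delta_j\Phi[A_{j+1}G]\|_2^2\Big)^{1/2}\|\beta\|_2
\lesssim M\|\alpha\|_2\|\beta\|_2 .
\]
Adding the $d$ directions proves the lemma.
\end{proof}

\end{document}
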